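# POSITIVE SURFACE TENSION BETWEEN SEPARATED PHASES OF NEAREST-NEIGHBOUR MODELS

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper considers whether the coexistence of distinct phases forces the interface between them to cost a free energy proportional to its area. The models treated have finitely many spin states and an arbitrary nearest-neighbour interaction on $\mathbb Z^d$, $d\ge3$, whose matrices of Boltzmann weights are positive, symmetric and invertible. First it is shown that relative entropy with respect to equilibrium controls the Dirichlet energy of the mean profile of every local observable. This extends Gaussian domination to interactions that are not positive definite. It is then deduced that the values taken by an order parameter in the pure phases form a compact set, and that every gap in this set carries a strictly positive surface tension. No small parameter, correlation inequality or symmetry between the phases is required. As applications, first order transitions with a gap are shown to persist under perturbation of the interaction, and the Ising antiferromagnet in a weak field and the Potts ferromagnet are treated at all temperatures below the critical one.

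## 1. Introduction

Consider a finite set of spin states $S$, and for each direction $i=1,\dots,d$ a symmetric matrix of weights $w_i:S\times S\to(0,\infty)$. The equilibrium distribution on the torus $\mathbb T_L=(\mathbb Z/L\mathbb Z)^d$ is
$$
\mu_L(\sigma)=\frac1{Z_L}\prod_{x\in\mathbb T_L}\prod_{i=1}^d w_i(\sigma_x,\sigma_{x+e_i}).\tag{1.1}
$$
The spatial average $m_L$ of a local observable $f$ serves as an order parameter. When several phases coexist, the least free energy per site compatible with a given value of $m_L$ is constant on an interval. At volume order, therefore, a value taken by a pure phase cannot be told apart from one that is reached only by mixing phases. The difference is expected to appear at surface order, where the cost of a mixture with order parameter in an interval $I$ is measured by the surface tension [2]
$$
\tau(I)=\liminf_{L\to\infty}\frac{-1}{2L^{d-1}}\ln\mu_L(m_L\in I).\tag{1.2}
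$$
Here $L$ will run through the powers of two.

To show that coexistence alone makes the surface tension positive is a long-standing problem, and the classical results use more. At low temperature, positivity comes from the contour estimates of Pirogov–Sinai theory [19]. For the Ising ferromagnet, Lebowitz and Pfister [18] proved it up to the critical point by correlation inequalities, and their theorem underlies Bodineau's work on slab percolation [4]. For the Potts model the random-cluster representation gives it for large $q$ [17], in the plane [1], and above the slab threshold [8].

Biskup and Kotecký [3] treated general reflection positive models. They showed that if mixed blocks have small chessboard weight, then the order parameter has a gap which no ergodic Gibbs state enters. The aim of this work is to prove the converse for $d\ge3$. The only assumption added to (1.1) is that the matrices $w_i$ are invertible, which holds on an open dense set of interactions. The main result, Theorem 3.5, gives for every compact interval $I$ that
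$$
\text{no pure phase has mean of }f\text{ in }I\quad\Longrightarrow\quad\tau(I)>0.\tag{1.3}
$$
In particular, if there are at most countably many pure phases, then any two of them are separated by a gap of positive surface tension.

The main tool is developed in Section 2. The Gaussian domination of Fröhlich, Simon and Spencer [13] uses reflections through bonds, and so requires a positive definite interaction. Their device of inserting norm-preserving operators between transfer matrices is adapted here to reflections through sites. An invertible transfer matrix turns every local observable into a local operator on one layer, and an observable that is odd under reflection becomes an antisymmetric operator. A related qualitative fact, that two adjacent layers determine a Gibbs state of the $O(N)$ model, is used in Ref. 21 to obtain reflection positivity and period reduction.

In Section 3 the resulting entropy inequality is applied to distributions conditioned on their block averages, in the spirit of the two-block estimate of Guo, Papanicolaou and Varadhan [16]. A block of side $R$ that resembles no pure phase is shown to cost at least a multiple of $R^{d-2}$. For $d\ge3$ this diverges, which supplies the small parameter for a Peierls argument.

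Section 4 contains applications. One of them strengthens, for $d\ge3$, a recent theorem of Jiang and Lang [10] on the antiferromagnet in a field. The Potts model is included to connect (1.2) with the definition of surface tension by mixed boundary conditions. That model has percolation methods of its own, and the claim of novelty rests on the general theorem. The case $d=2$, hard constraints and singular matrices $w_i$ are not covered.

## 2. The Entropy Inequality

**Definition 2.1.** An interaction $w=(w_i)_{i=1}^d$ is *admissible* if each $w_i$ is a symmetric invertible matrix with positive entries.

The Potts weights $e^{\beta\delta_{st}}$ are admissible for every real $\beta\neq0$. A single-site potential replaces $w_i(s,t)$ by $\lambda(s)w_i(s,t)\lambda(t)$ with $\lambda>0$, and so preserves admissibility.

Throughout, $w$ is admissible and $L$ is even. A function $f$ is *local* if it depends on finitely many spins, and $L$ is always taken large compared with its support. The translate of $f$ by $x$ is denoted $f_x$. Constants $C$ may depend on $f$, $w$ and $d$, but not on $L$. In this section and in Lemma 3.2 and Proposition 3.3, they can be chosen uniformly for $w$ in compact sets of admissible interactions.

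Cut the torus into layers orthogonal to $e_1$, each a copy of $Y=(\mathbb Z/L\mathbb Z)^{d-1}$. On $\bigotimes_{y\in Y}\mathbb R^S$ define
$$
T=DWD,\qquad W=\bigotimes_{y\in Y}w_1,\qquad D(\xi)=\prod_{y\in Y}\prod_{i\ge2}w_i(\xi_y,\xi_{y+e_i})^{1/2},
$$
where $D$ acts as a diagonal matrix. Then $T$ is symmetric and invertible, and $Z_L=\operatorname{Tr}T^L$. An operator is *supported* in $B\subset Y$ if it is the tensor product of an operator on the factors in $B$ with the identity on the others.

**Definition 2.2.** Let $F$ be a function of the configurations $\xi_{-n},\dots,\xi_n$ in the layers $-n,\dots,n$, where $n\ge1$. Define the matrices
$$
K(F)(\xi_{-n},\xi_n)=\sum_{\xi_{-n+1},\dots,\xi_{n-1}}F\prod_{j=-n}^{n-1}T(\xi_j,\xi_{j+1}),\qquad O(F)=T^{-n}K(F)T^{-n}.
$$
Let $\theta F$ denote the image of $F$ under reflection in the plane $x_1=0$.

**Lemma 2.3.** *The map $O$ is linear, $O(1)=I$ and $O(\theta F)=O(F)^{\mathsf T}$. If $F$ depends only on the spins in $[-n,n]^d$, then $O(F)$ is supported in $[-3n,3n]^{d-1}$, and its operator norm is bounded independently of $L$. If $F_1,\dots,F_k$ are translates of such functions by points of $\{0\}\times Y$ at mutual $\ell^\infty$-distance greater than $6n$, then*
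$$O(F_1\cdots F_k)=O(F_1)\cdots O(F_k).$$

*Proof.* The first statement follows from the definition and the symmetry of $T$. For the others, by linearity it suffices to take $F=\prod_jg_j(\xi_j)$. Regarding each $g_j$ as a diagonal matrix gives $K(F)=g_{-n}Tg_{-n+1}\cdots Tg_n$, so that
$$
O(F)=\prod_{j=-n}^{n}T^jg_jT^{-j},\tag{2.1}
$$
with $j$ increasing from left to right.

Conjugation by $W^{\pm1}$ preserves the support of an operator, since $W$ is a tensor product. Conjugation by $D^{\pm1}$ enlarges it by at most one step, since the factors of $D$ that do not meet the support cancel. Each factor in (2.1) is therefore supported in $[-3n,3n]^{d-1}$, where it acts by a matrix independent of $L$.

Finally, conjugation is multiplicative, and the factors arising from different $F_l$ commute because their supports are disjoint. ∎

**Theorem 2.4.** *For every local $f$ there exists $C$ such that, for all real numbers $a_{x,i}$,*
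$$
\mu_L\Big(\exp\sum_{x\in\mathbb T_L}\sum_{i=1}^d a_{x,i}\,(f_{x+2e_i}-f_x)\Big)\le\exp\Big(C\sum_{x,i}a_{x,i}^2\Big).\tag{2.2}
$$

*Proof.* Let $g$ depend on the spins in $[-n,n]^d$ and satisfy $\theta g=-g$. It will first be shown that
$$
\mu_L\Big(\exp\sum_xa_xg_x\Big)\le\exp\Big(C\sum_xa_x^2\Big).\tag{2.3}
$$
By Lemma 2.3 the matrix $A=O(g)$ is antisymmetric, so for real $a$
$$
\|I+aA\|^2=\|I+a^2A^{\mathsf T}A\|=1+a^2\|A\|^2.\tag{2.4}
$$

Call $X\subset\mathbb T_L$ *sparse* if, in each coordinate, any two of its points either agree or are at distance greater than $6n$. For such a set let
$$B_j=\prod_{x\in X,\ x_1=j}(I+a_xA_x),$$
where $A_x$ is the translate of $A$ by $(x_2,\dots,x_d)$ and an empty product is $I$. By Lemma 2.3, inserting the factors $1+a_xg_x$ with $x_1=j$ into the partition function replaces the matrix $T^{2n}$ between the layers $j-n$ and $j+n$ by $T^nB_jT^n$. The slabs concerned are disjoint, and hence
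$$
Z_L\,\mu_L\Big(\prod_{x\in X}(1+a_xg_x)\Big)=\operatorname{Tr}\prod_{j=1}^LB_jT\le\operatorname{Tr}|T|^L\prod_{j=1}^L\|B_j\|,
$$
by Hölder's inequality for Schatten norms. Since $L$ is even, $\operatorname{Tr}|T|^L=Z_L$. By (2.4) the expectation is at most $\exp\big(\frac12\|A\|^2\sum_Xa_x^2\big)$.

Apply this to those $x\in X$ with $|a_x|\,\|g\|_\infty\le\frac12$, using that $e^u\le(1+u)e^{u^2}$ for $|u|\le\frac12$. For the remaining $x$ use $a_xg_x\le2\|g\|_\infty^2a_x^2$. This proves (2.3) when $a$ is supported on a sparse set. Colouring each coordinate greedily partitions $\mathbb T_L$ into at most $(12n+1)^d$ sparse sets, and Hölder's inequality then gives (2.3) in general.

Now let $k=(\theta f)_{-e_1}$, so that $\theta k=f_{e_1}$ and
$$
f-f_{2e_1}=(f-\theta f)+(k-\theta k)_{e_1}.
$$
Both terms are translates of odd local functions. The same argument applies in every direction, and a further use of Hölder's inequality gives (2.2). ∎

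Write $H(\nu|\mu_L)=\sum_\sigma\nu(\sigma)\ln\big(\nu(\sigma)/\mu_L(\sigma)\big)$ for the relative entropy.

**Corollary 2.5.** *For every local $f$ and every probability distribution $\nu$ on $S^{\mathbb T_L}$,*
$$
\sum_{x,i}\big(\nu(f_{x+2e_i})-\nu(f_x)\big)^2\le C\,H(\nu|\mu_L).\tag{2.5}
$$

*Proof.* Let $u_{x,i}=\nu(f_{x+2e_i}-f_x)$. The Gibbs inequality $\nu(G)\le H(\nu|\mu_L)+\ln\mu_L(e^G)$ and (2.2) give $a\cdot u\le H(\nu|\mu_L)+C|a|^2$. Take $a=u/(2C)$. ∎

**Remark 2.6.** Let $\mu$ be any Gibbs state on $\mathbb Z^d$, and regard its marginal on $[0,L)^d$ as a distribution $\nu$ on the torus. Changing the boundary condition affects $O(L^{d-1})$ weights, so
$$
\nu\le e^{CL^{d-1}}\mu_L\quad\text{and}\quad H(\nu|\mu_L)\le CL^{d-1}.\tag{2.6}
$$
Hence the mean profile of every Gibbs state has Dirichlet energy $O(L^{d-1})$ in a box of side $L$. Dobrushin's interface states show that this order is optimal for $d\ge3$.

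## 3. The Surface Tension

From now on $d\ge3$. Let $\Gamma=2\mathbb Z^d$, and let $\Gamma_L$ be its image in the torus.

**Definition 3.1.** A *pure phase* is a Gibbs state that is invariant and ergodic under $\Gamma$. For a local function $f$ define
$$
\mathcal M_f=\{\mu(f):\mu\text{ is a pure phase}\}.
$$
A *gap* is a bounded open interval disjoint from $\mathcal M_f$. For a rectangular box $U$, let $m(U)$ be the average of $f_x$ over $x\in U\cap\Gamma$. For $r$ even and $x\in\Gamma$ let $m_r(x)=m(x+[0,r)^d)$ and $m_r=m_r(0)$.

By Remark 2.6 every periodic Gibbs state is $\Gamma$-invariant, so nothing is lost by fixing the period. Every $\Gamma$-invariant Gibbs state is a mixture of pure phases [14, Theorem 14.17].

In what follows $r$ and $R$ are powers of two, at least $2$, which divide $L$. Let $\bar f_r$ be the random function on $\Gamma_L$ that equals $m_r(rz)$ on each block $rz+[0,r)^d$. For a distribution $\nu$ on the torus and a random function $G$ on $\Gamma_L$, define
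$$
\|G\|_\nu^2=\frac1{|\Gamma_L|}\sum_{x\in\Gamma_L}\nu\big(G(x)^2\big),\qquad h(\nu)=L^{-d}H(\nu|\mu_L).
$$

**Lemma 3.2.** *For $r\le R$ and every $\nu$,*
$$
\|\bar f_r-\bar f_R\|_\nu\le CR\sqrt{h(\nu)}+\eta_r,\qquad\text{where }\ \eta_r=Cr^{1-d/2}\sqrt{\ln r}.
$$

*Proof.* Let $\nu^\omega$ be $\nu$ conditioned on the value $\omega$ of the whole function $\bar f_r$. Since $f$ takes finitely many values, each block average takes at most $r^C$ values. The Shannon entropy of $\omega$ is therefore at most $C(L/r)^d\ln r$. As $\omega$ is a function of $\sigma$, the average of $H(\nu^\omega|\mu_L)$ over $\omega$ equals $H(\nu|\mu_L)$ plus this Shannon entropy.

The function $u(x)=\nu^\omega(f_x)$ on $\Gamma_L$ has block averages $\bar f_r$ at scale $r$ and $\bar f_{2r}$ at scale $2r$, both being determined by $\omega$. Jensen's inequality, the Poincaré inequality in each block of side $2r$, and (2.5) give
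$$
\sum_{\Gamma_L}(\bar f_r-\bar f_{2r})^2\le\sum_{\Gamma_L}(u-\bar f_{2r})^2\le Cr^2\sum_{x\in\Gamma_L,\,i}\big(u(x+2e_i)-u(x)\big)^2\le Cr^2H(\nu^\omega|\mu_L).
$$
Averaging over $\omega$,
$$
\|\bar f_r-\bar f_{2r}\|_\nu^2\le Cr^2\big(h(\nu)+r^{-d}\ln r\big).
$$
Take square roots and sum over the scales $r,2r,\dots,R/2$. The second terms sum to at most $\eta_r$ because $d\ge3$. ∎

**Proposition 3.3.** *Every pure phase $\mu$ satisfies*
$$\mu\big((m_r-\mu(f))^2\big)\le\eta_r^2.\tag{3.1}$$
*If admissible interactions $w^j$ converge to an admissible $w$, then every weak limit of pure phases of $w^j$ is a pure phase of $w$. In particular $\mathcal M_f$ is compact.*

*Proof.* Apply Lemma 3.2 to the marginal of $\mu$ on $[0,L)^d$, for which $h\le C/L$ by (2.6). Let $L\to\infty$, noting that the blocks near the boundary form a vanishing fraction. Then the average of $\mu\big((m(B)-m_R)^2\big)$ over the $r$-blocks $B$ of $[0,R)^d$ is at most $\eta_r^2$. Each $m(B)$ has the law of $m_r$, and $m_R\to\mu(f)$ in $L^2(\mu)$ by the ergodic theorem. This proves (3.1).

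A weak limit of pure phases of $w^j$ is a $\Gamma$-invariant Gibbs state of $w$. The constants are locally uniform in the interaction, so the limit satisfies (3.1) for every local function. Since $\eta_r\to0$, it is ergodic. ∎

The next result extends this concentration from pure phases to all distributions of sufficiently small relative entropy.

**Proposition 3.4.** *For every $\epsilon>0$ there exist $c>0$ and $R_0$ such that, if $R\ge R_0$ and $h(\nu)\le cR^{-2}$, then*
$$\|\operatorname{dist}(\bar f_R,\mathcal M_f)\|_\nu<\epsilon.$$

*Proof.* Fix $r$ with $\eta_r<\epsilon/4$. By Lemma 3.2, $\|\bar f_r-\bar f_R\|_\nu<\epsilon/2$ if $c$ is small and $R\ge r$. It is therefore sufficient to show that $\|\operatorname{dist}(\bar f_r,\mathcal M_f)\|_\nu\le\epsilon/2$ whenever $L$ is large and $h(\nu)$ is small.

Suppose that this fails along a sequence $\nu_j$ with $L_j\to\infty$ and $h(\nu_j)\to0$. Average $\nu_j$ over the translations in $r\mathbb Z^d$, and pass to a subsequence converging locally to a measure $\nu^*$ on $S^{\mathbb Z^d}$. Then
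$$
\nu^*\big(\operatorname{dist}(m_r,\mathcal M_f)^2\big)\ge\epsilon^2/4.\tag{3.2}
$$
Applying (2.5) to every local function shows that $\nu^*$ is $\Gamma$-invariant.

To see that $\nu^*$ is a Gibbs state, take a local function $k$ and a finite set $B$, and let $g=k-\gamma_Bk$, where $\gamma_B$ is the Gibbs specification in $B$. Let $X\subset\mathbb T_L$ be a sufficiently well separated set. Conditionally on the spins outside $\bigcup_{x\in X}(x+B)$, the variables $g_x$, $x\in X$, are independent, bounded and centred under $\mu_L$. Hoeffding's lemma and Hölder's inequality give (2.3) for this $g$. As in Corollary 2.5, $\sum_x\nu_j(g_x)^2\le CH(\nu_j|\mu_{L_j})$. Hence $\nu^*(g)=0$, which is the DLR equation.

Thus $\nu^*$ is a mixture of pure phases. By (3.1) the left-hand side of (3.2) is at most $\eta_r^2<\epsilon^2/16$, a contradiction. ∎

The chessboard estimate for reflections through sites will be used in the following form (see Ref. 12 and [11, Theorem 10.11]). It holds for every measure (1.1) with symmetric weights. Let $L$ be a multiple of $2K$, and tile the torus by closed cubes of side $K$. If $A_1,\dots,A_k$ are events depending on the spins in distinct cubes, then
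$$
\mu_L\Big(\bigcap_lA_l\Big)\le\prod_l\mu_L(A_l^{\#})^{(K/L)^d},\tag{3.3}
$$
where $A^\#$ is the intersection of all images of $A$ under successive reflections in faces of the cubes. In particular, $A^\#$ implies all translates of $A$ by $2K\mathbb Z^d$.

**Theorem 3.5.** *Let $d\ge3$, let $w$ be admissible, and let $(a,b)$ be a gap for the local function $f$. For every $0<\epsilon<(b-a)/2$ there exist $c>0$ and a power of two $L_0$ such that the following holds for every multiple $L$ of $L_0$. With $\mu_L$-probability at least $1-e^{-cL^{d-1}}$, one of two alternatives occurs:*

1. *$m(U)<a+\epsilon$ for every box $U\subset\mathbb T_L$ with $|U|\ge\epsilon L^d$;*
2. *$m(U)>b-\epsilon$ for every such box.*

*Proof.* Let $R$ be a large power of two, to be fixed later, and let $L$ be a multiple of $8R$. Call $x\in\Gamma_L$ *low* if $m_R(x)\le a+\epsilon/2$, *high* if $m_R(x)\ge b-\epsilon/2$, and *bad* otherwise. Since
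$$|m_R(x+2e_i)-m_R(x)|\le4\|f\|_\infty/R,$$
for large $R$ a low point and a high point are never neighbours in $\Gamma_L$.

The first step is to estimate the cost of a periodic array of bad points. Let $E$ be the event that all points of $8R\mathbb Z^d$ are bad. If $\mu_L(E)>0$, the distribution $\nu=\mu_L(\cdot\,|E)$ satisfies
$$
H(\nu|\mu_L)=-\ln\mu_L(E),\qquad\|\operatorname{dist}(\bar f_R,\mathcal M_f)\|_\nu\ge8^{-d/2}\epsilon/2.
$$
By Proposition 3.4 there is therefore $c_1>0$, independent of $R$ and $L$, such that for large $R$
$$
\mu_L(E)\le\exp(-c_1L^dR^{-2}).\tag{3.4}
$$

Next let $N=L/R$, and divide the torus into closed cells $Rz+[0,R]^d$ with $z\in\{1,\dots,N\}^d$. Call a cell bad if it contains a bad point. In any other cell the points of $\Gamma_L$ are all low or all high, and the cell is labelled accordingly. Adjacent cells share a point of $\Gamma_L$, so a low cell is never adjacent to a high one.

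Let $Z$ be a set of cells. At least $8^{-d}|Z|$ of them have indices in a single class modulo $8$. Choose a point of $\Gamma_L$ in each of these, which can be done in at most $R^d$ ways per cell. For large $R$, whether the point chosen in the cell $z$ is bad depends only on the spins in $Rz+[-R,3R]^d$. These cubes belong to one tiling of side $K=4R$. By (3.3), (3.4) and the translation invariance of $\mu_L$,
$$
\mu_L(\text{all cells of }Z\text{ are bad})\le\rho_R^{|Z|},\qquad\rho_R=\big(R^de^{-c_1R^{d-2}}\big)^{8^{-d}}.\tag{3.5}
$$
Since $d\ge3$, $\rho_R\to0$ as $R\to\infty$.

Set $\delta=\epsilon^2/\big(8(\|f\|_\infty+|a|+|b|)\big)$, and fix $R$ so large that Lemma A.1 applies with this $\delta$. Outside an event of probability $e^{-c_2N^{d-1}}$, either all but a fraction $\delta$ of the cells are low, or all but a fraction $\delta$ are high.

Suppose that the first case occurs, and let $|U|\ge\epsilon L^d$. Every side of $U$ has length at least $\epsilon L$, so for large $L$ at most a fraction $2\delta/\epsilon$ of the points of $U\cap\Gamma$ fail to be low. The average of $m_R(x)$ over $U\cap\Gamma$ is then at most $a+3\epsilon/4$. It differs from $m(U)$ by $O(R/(\epsilon L))$, which gives alternative 1 for large $L$. The second case gives alternative 2 in the same way. ∎

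**Corollary 3.6.** *If a compact interval $I$ is disjoint from $\mathcal M_f$, then $\tau(I)>0$. If moreover $I$ has non-empty interior and $\mathcal M_f$ has points on both sides of $I$, then $\tau(I)<\infty$.*

*Proof.* Since $\mathcal M_f$ is compact, $I\subset[a+\epsilon,b-\epsilon]$ for some gap $(a,b)$ and some small $\epsilon$. Theorem 3.5 with $U=\mathbb T_L$ gives the first statement.

For the second, write an interior point of $I$ as $s\mu'(f)+(1-s)\mu''(f)$, with $\mu',\mu''$ pure phases. Cut the torus into two slabs with proportions tending to $s$ and $1-s$, and let $\nu$ be the product of the marginals of $\mu'$ and $\mu''$ on these slabs. Then $\nu(m_L\in I)\to1$ by the ergodic theorem, and $\nu\le e^{CL^{d-1}}\mu_L$ as in (2.6). ∎

**Remark 3.7.** Let $\mu'$ and $\mu''$ be distinct pure phases, and choose a local $f$ with $\mu'(f)<\mu''(f)$. Corollary 3.6 gives a dichotomy. Either every number between these two values is the mean of $f$ in some pure phase, or there is an interval between them whose probability is $e^{-\Theta(L^{d-1})}$ along the powers of two. The first alternative requires a continuum of pure phases.

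## 4. Applications

### 4.1. Persistence of First Order Transitions

In the Pirogov–Sinai regime a first order transition survives small changes of the interaction. The uniformity of (3.1) gives the same conclusion whenever there is a gap.

Given $\varphi:S\to\mathbb R$, let $w^{(h)}$ be the interaction obtained from $w$ by adding the weight $e^{h\varphi(\sigma_x)}$ at every site.

**Proposition 4.1.** *Let $I$ be a compact interval disjoint from $\mathcal M_f(w)$. Then $I$ is disjoint from $\mathcal M_f(v)$ for all admissible $v$ near $w$.*

*Suppose further that $f=2^{-d}\sum_{y\in\{0,1\}^d}\varphi(\sigma_y)$, and that $\mathcal M_f(w)$ has points on both sides of $I$. Then for every $h_0>0$ and all $v$ sufficiently near $w$, there exists $|h|\le h_0$ such that $v^{(h)}$ has pure phases on both sides of $I$ and satisfies $\tau(I)>0$.*

*Proof.* The first statement follows from Proposition 3.3 and the compactness of the set of probability measures.

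For the second, decrease $h_0$ so that the first statement applies to $v^{(h)}$ for all $|h|\le h_0$ and $v$ near $w$. The mean of $f$ in a pure phase of $w^{(h)}$ is a subgradient of the pressure, which is convex in $h$. Hence all pure phases of $w^{(h_0)}$ lie above $I$, and all those of $w^{(-h_0)}$ lie below $I$. By Proposition 3.3 the same holds with $v$ in place of $w$, for $v$ near $w$.

Consider the set of $h\in[-h_0,h_0]$ for which $v^{(h)}$ has a pure phase above $I$, and the set for which it has one below $I$. These are closed by Proposition 3.3, are non-empty, and cover the interval. They must therefore intersect, and Corollary 3.6 applies at a common point. ∎

### 4.2. The Ising Antiferromagnet in a Field

Let $S=\{\pm1\}$ and $w_i(s,t)=\exp\big(-\beta st+h(s+t)/(2d)\big)$, and let $\beta_c$ be the critical point of the ferromagnet. Jiang and Lang [10] proved that the Gibbs state is not unique when $\beta>\beta_c$ and $|h|$ is small.

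**Proposition 4.2.** *Let $d\ge3$, $\beta>\beta_c$ and $f=\frac12(\sigma_0-\sigma_{e_1})$, and let $m^*$ be the spontaneous magnetisation of the ferromagnet at $\beta$. For every $0<m<m^*$ and all sufficiently small $|h|$,*
$$0<\tau([-m,m])<\infty.$$

*Proof.* At $h=0$, reversing the spins on the odd sublattice gives the ferromagnet. Its translation invariant Gibbs states are mixtures of the plus and minus states [5]. Averaging a pure phase over translations and using uniqueness of the ergodic decomposition shows that $\mathcal M_f=\{\pm m^*\}$.

By Proposition 4.1, $[-m,m]$ is disjoint from $\mathcal M_f$ for small $|h|$. Translation by $e_1$ shows that $\mathcal M_f=-\mathcal M_f$, so there are pure phases on both sides. Apply Corollary 3.6. ∎

### 4.3. The Potts Model

Let $S=\{1,\dots,q\}$ with $q\ge2$, and $w_i(s,t)=e^{\beta\delta_{st}}$ with $\beta>0$. The standard properties of the random-cluster model used here can be found in Ref. 15. Put $p=1-e^{-\beta}$, and write $\phi^0$ and $\phi^1$ for the free and wired measures. For $\beta>\beta_c$ the probability $\theta^0=\phi^0(0\leftrightarrow\infty)$ is positive. A gap can be identified without classifying the pure phases.

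**Lemma 4.3.** *For $\beta>\beta_c$ and each colour $j$, the interval $(-\theta^0/q,\theta^0/q)$ is a gap for $f^j=\mathbf 1\{\sigma_0=j\}-1/q$.*

*Proof.* Let $\mu$ be a pure phase. Open each edge between equal spins independently with probability $p$, and let $P$ be the joint law, which is $\Gamma$-ergodic.

Given the spins on the boundary of a box $\Lambda$ of side $L$, the edges in $\Lambda$ have law $\phi^1_\Lambda$ conditioned on there being no open path between boundary sites of different colours. This condition holds when all edges meeting the boundary are closed. Hence $P\le e^{CL^{d-1}}\phi_\Lambda^1$ on events determined by the edges of $\Lambda$.

Let $E$ be an increasing event on a finite edge set $B$, and let $A$ depend on finitely many edges outside $B$. Put $g=\mathbf 1_A\big(\mathbf 1_E-\phi_B^0(E)\big)$. By the comparison between boundary conditions, well separated translates of $g$ are submartingale increments under $\phi^1_\Lambda$. Split the $\Gamma$-translates of $g$ inside $\Lambda$ into a bounded number of such families and apply Azuma's inequality. For each $t>0$, their average is less than $-t$ with $\phi^1_\Lambda$-probability at most $Ce^{-cL^d}$. The $P$-probability of this event therefore tends to zero, and the ergodic theorem gives
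$$
P(E\cap A)\ge\phi^0_B(E)\,P(A).\tag{4.1}
$$

Taking $B$ to be one edge shows that the edge process is insertion tolerant, and it is deletion tolerant by construction. The Burton–Keane theorem [7], applied after averaging over translations, shows that there is at most one infinite cluster. Taking $A$ trivial and $B\uparrow\mathbb Z^d$ in (4.1) gives $\vartheta=P(0\leftrightarrow\infty)\ge\theta^0$.

By ergodicity the infinite cluster has a deterministic colour $i$, while a finite cluster has a uniformly distributed colour. Hence $\mu(f^j)=\vartheta(\delta_{ij}-1/q)$, which has modulus at least $\theta^0/q$. ∎

Let $Z^{1,2}_{\ell,M}$ be the partition function of the box $[0,\ell]^{d-1}\times[-M,M]$, including all its edges, with boundary colour $1$ where $x_d>0$ and colour $2$ elsewhere. Let $Z^{1,1}_{\ell,M}$ correspond to the constant boundary colour $1$.

**Proposition 4.4.** *For $d\ge3$, $q\ge2$ and $\beta>\beta_c$ there exists $c>0$ such that*
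$$Z^{1,2}_{\ell,M}\le e^{-c\ell^{d-1}}Z^{1,1}_{\ell,M}\qquad\text{for all }\ell,M\ge1.$$

*Proof.* The ratio of the two partition functions is $\phi^1(\mathcal D)$, where $\phi^1$ is the wired measure of the box and $\mathcal D$ is the event that no open path in the box joins the two parts of its boundary.

Take $L$ to be a large multiple of $\ell$. Tile the two slabs of half-width $M$ about $x_d=0$ and $x_d=L/2$ by translates of the box, and let $G$ be the event that $\mathcal D$ occurs in all of them. As $\mathcal D$ is decreasing, the FKG inequality and the comparison between boundary conditions give
$$
\phi_{\mathbb T_L}(G)\ge\phi^1(\mathcal D)^{2(L/\ell)^{d-1}}.\tag{4.2}
$$
An open path across a slab would at some stage pass from an upper to a lower boundary site within one box. So on $G$ no cluster meets both of the regions $U_1,U_2$ that lie between the slabs.

Apply Theorem 3.5 to each $f^j$, with the gap of Lemma 4.3 and $\epsilon=\theta^0/(2q)\le\frac14$. For $L$ also a multiple of $L_0$, this gives an event $\mathcal G$ of probability at least $1-qe^{-cL^{d-1}}$ on which the averages of each $f^j$ over $U_1$ and $U_2$ are non-zero and of equal sign. These $q$ signs are not all the same, since $\sum_jf^j=0$.

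Given an edge configuration in $G$, apply one uniformly random permutation to the colours of all clusters meeting $U_1$. This preserves the conditional law of the spins. The original and the permuted configurations both lie in $\mathcal G$ with probability at most $\frac12$, because the permutation must then preserve a non-constant vector of signs. Hence $\mathcal G$ fails with conditional probability at least $\frac14$, and
$$\phi_{\mathbb T_L}(G)\le4qe^{-cL^{d-1}}.$$
Combining this with (4.2) and letting $L\to\infty$ gives $\phi^1(\mathcal D)\le e^{-c\ell^{d-1}/2}$. ∎

## Appendix A. A Peierls Estimate

The argument follows the approach of Deuschel and Pisztora [9]. It is given in full because (3.5) is weaker than domination by independent percolation. A set is $*$-connected if it is connected under $\ell^\infty$-adjacency. Two facts about the box $\Lambda=\{1,\dots,N\}^d$ are needed.

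(i) If $A\subset\Lambda$ is connected and $B$ is a component of $\Lambda\setminus A$, then the points of $B$ adjacent to $A$ form a $*$-connected set [9, 20].

(ii) If $B\subset\Lambda$ and $|B|\le N^d/2$, then at least $c|B|^{(d-1)/d}$ edges of $\Lambda$ leave $B$ [6].

**Lemma A.1.** *For every $\delta>0$ there exist $\rho,c>0$, independent of $N$, with the following property. Let the points of $\Lambda$ be labelled low, high or bad at random, so that no low point is adjacent to a high one and every set $Z$ is entirely bad with probability at most $\rho^{|Z|}$. Then the probability that at least $\delta N^d$ points are not low and at least $\delta N^d$ points are not high is at most $e^{-cN^{d-1}}$.*

*Proof.* For each $*$-connected component $\gamma$ of the bad set, let $V(\gamma)$ be the complement in $\Lambda$ of one largest component of $\Lambda\setminus\gamma$. Every other component has at most $N^d/2$ points, and at most $2d|\gamma|$ edges leave these components in total. By (ii), $|V(\gamma)|\le C|\gamma|^{d/(d-1)}$.

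Let $x$ be low and $y$ high. Apply (i) with $A$ the component of $x$ in the low set and $B$ the component of $y$ in $\Lambda\setminus A$. This gives a $*$-connected bad set separating $x$ from $y$, so one of the two points lies in some $V(\gamma)$. Hence the sets $V(\gamma)$ cover all low points or all high points, and they also cover all bad points. On the event in question it follows that
$$\sum_\gamma|\gamma|^{d/(d-1)}\ge\delta N^d/C.$$

Define $\psi(\gamma)=\min\{|\gamma|,\,N^{-1}|\gamma|^{d/(d-1)}\}$. Distinguishing whether or not some $\gamma$ has $|\gamma|\ge N^{d-1}$, the event implies that $\sum_\gamma\psi(\gamma)\ge2cN^{d-1}$, where $2c=\min\{1,\delta/C\}$.

The number of $*$-connected subsets of $\Lambda$ of size $k$ is at most $N^d\kappa^k$ for some $\kappa=\kappa(d)$, and such a set satisfies $e^\psi-1\le\psi e^\psi\le k^2e^k/N$. Expand $\prod_\gamma\big(1+(e^{\psi(\gamma)}-1)\big)$ as a sum over families of disjoint $*$-connected bad sets. The hypothesis then gives
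$$
\mathbb E\exp\sum_\gamma\psi(\gamma)\le\exp\Big(N^{d-1}\sum_{k\ge1}k^2(e\kappa\rho)^k\Big)\le e^{cN^{d-1}}
$$
for $\rho$ sufficiently small. Markov's inequality completes the proof. ∎

## References

1. V. Beffara and H. Duminil-Copin, The self-dual point of the two-dimensional random-cluster model is critical for $q\ge1$, *Probab. Theory Related Fields* 153 (2012).
2. K. Binder, Monte Carlo calculation of the surface tension for two- and three-dimensional lattice-gas models, *Phys. Rev. A* 25 (1982).
3. M. Biskup and R. Kotecký, Forbidden gap argument for phase transitions proved by means of chessboard estimates, *Comm. Math. Phys.* 264 (2006).
4. T. Bodineau, Slab percolation for the Ising model, *Probab. Theory Related Fields* 132 (2005).
5. T. Bodineau, Translation invariant Gibbs states for the Ising model, *Probab. Theory Related Fields* 135 (2006).
6. B. Bollobás and I. Leader, Edge-isoperimetric inequalities in the grid, *Combinatorica* 11 (1991).
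7. R. M. Burton and M. Keane, Density and uniqueness in percolation, *Comm. Math. Phys.* 121 (1989).
8. R. Cerf and A. Pisztora, Phase coexistence in Ising, Potts and percolation models, *Ann. Inst. H. Poincaré Probab. Statist.* 37 (2001).
9. J.-D. Deuschel and A. Pisztora, Surface order large deviations for high-density percolation, *Probab. Theory Related Fields* 104 (1996).
10. J. Jiang and S. Lang, Phase transition in the antiferromagnetic Ising model with external field, arXiv:2610.05184.
11. S. Friedli and Y. Velenik, *Statistical Mechanics of Lattice Systems*, Cambridge University Press, 2017.
12. J. Fröhlich, R. Israel, E. H. Lieb and B. Simon, Phase transitions and reflection positivity I, *Comm. Math. Phys.* 62 (1978).
13. J. Fröhlich, B. Simon and T. Spencer, Infrared bounds, phase transitions and continuous symmetry breaking, *Comm. Math. Phys.* 50 (1976).
14. H.-O. Georgii, *Gibbs Measures and Phase Transitions*, 2nd ed., de Gruyter, 2011.
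15. G. Grimmett, *The Random-Cluster Model*, Springer, 2006.
16. M. Z. Guo, G. C. Papanicolaou and S. R. S. Varadhan, Nonlinear diffusion limit for a system with nearest neighbor interactions, *Comm. Math. Phys.* 118 (1988).
17. L. Laanait, A. Messager, S. Miracle-Solé, J. Ruiz and S. Shlosman, Interfaces in the Potts model I, *Comm. Math. Phys.* 140 (1991).
18. J. L. Lebowitz and C.-E. Pfister, Surface tension and phase coexistence, *Phys. Rev. Lett.* 46 (1981).
19. S. A. Pirogov and Ya. G. Sinai, Phase diagrams of classical lattice systems, *Theoret. Math. Phys.* 25 (1975).
20. Á. Timár, Boundary-connectivity via graph theory, *Proc. Amer. Math. Soc.* 141 (2013).
21. Universal rotational invariance of three-dimensional spin models, preprint, arXiv:2612.26587, Section 7.3.
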